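\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{A\arabic{assumption}}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\hus}{\mathfrak w}
\newcommand{\WC}{W_{\mathrm C}}
\newcommand{\ih}{\tfrac{i}{\hbar}}
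\newcommand{\one}{\mathbf 1}

\title{\textbf{From many-body Schr\"odinger dynamics to the magnetic Vlasov equation: optimal rate, Coulomb forces and strong fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ spinless fermions, with $\hbar=N^{-1/3}$, in a non-constant magnetic field of strength $\beta\ge1$. For a fixed field and an interaction in $W^{2,\infty}$, Chen and Stegm\"uller proved that the Husimi measures converge weakly to the solution of the magnetic Vlasov equation. We prove a stability estimate with error $\sqrt{\hbar\beta}$. This error is optimal, and equals $N^{-1/6}$ for a fixed field. The estimate holds for every antisymmetric initial state, without energy or moment bounds. It covers the uncut Coulomb and Newton potentials, with the optimal error if the limiting force is Lipschitz and with a subpolynomial loss otherwise. The field may grow with $N$ throughout the range $\hbar\beta\to0$, beyond which the Husimi measures have no compactly supported limit. If the gradient of the field is also large, we derive the guiding-centre Vlasov equation with error $\sqrt{\hbar\beta}+\beta^{-1}$.
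\end{abstract}

\noindent\textbf{Keywords:} Magnetic Vlasov equation $\cdot$ Interacting fermions $\cdot$ Husimi measure $\cdot$ Coulomb interaction $\cdot$ Strong magnetic field $\cdot$ Convergence rate

\section{Introduction}
Let $\Psi_t\in L^2(\R^{3N})$ be a normalized antisymmetric solution of
\begin{equation}\label{eq:S}
i\hbar\partial_t\Psi_t=H\Psi_t,\qquad H=\sum_{j=1}^N\Big(\tfrac12\Pi_j^2+V(x_j)\Big)+\frac1N\sum_{i<j}W(x_i-x_j),\qquad \Pi=-i\hbar\nabla+A,
\end{equation}
where $\hbar=N^{-1/3}$. With $B=\nabla\times A$, its classical counterpart is the magnetic Vlasov equation
\begin{equation}\label{eq:V}
\partial_tf+v\cdot\nabla_qf-\big(v\times B+\nabla V+E_t\big)\cdot\nabla_vf=0,\qquad E_t=\nabla W*\rho_t,\qquad \rho_t=\int f_t\,dv .
\end{equation}
Chen and Stegm\"uller \cite[Thm.~1.1]{CS} derived \eqref{eq:V} from \eqref{eq:S} for fixed $A$ and $W\in W^{2,\infty}$, by a compactness argument. We determine the rate of this limit, admit the Coulomb singularity, and let the field grow with $N$.

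\subsection{Literature Review}
For $A=0$ and regular interactions, the limit goes back to Narnhofer and Sewell \cite{NS} and Spohn \cite{Sp}. Rates can be obtained by passing through the Hartree equation \cite{BPS,BPSS}. The direct approach through Husimi measures is due to Chen, Lee and Liew \cite{CLL}. For singular interactions, Porta, Rademacher, Saffirio and Schlein \cite{PRSS} treat the Coulomb potential under an assumption on the Hartree--Fock solution. Chong, Lafleche and Saffirio \cite{CLS} treat $|x|^{-s}$ with $s<1/2$ for mixed states, and $1/2\le s\le1$ on a small time scale or with a cutoff.

For a constant magnetic field, the Hartree--Fock equation was derived in \cite{BBMN}. For non-constant fields, Chong and You \cite{CY} pass from Hartree--Fock to Vlasov--Poisson, and Ben Porat \cite{BP} obtains fluid equations from Coulomb quantum dynamics. The closest result to ours is \cite{CS}.

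In strong fields, the guiding-centre limit of the classical equation is justified in \cite{Bo,FR}. P\'erice and Rougerie \cite{PR} derive a drift equation from the two-dimensional Hartree equation. Fournais and Madsen \cite{FM} study $N$-body ground states in strong constant fields. None of the works cited gives a rate from \eqref{eq:S} to \eqref{eq:V} in a non-constant field, or a kinetic limit of \eqref{eq:S} in a strong non-uniform field.

\subsection{Setting and the Main Results}
Let $N\ge2$. The field strength $\beta\in[1,\hbar^{-1}]$ and the potentials may depend on $N$. Put
\[
\ell=\sqrt{\hbar/\beta},\qquad \sigma=\sqrt{\hbar\beta}=\beta\ell=\hbar/\ell,\qquad \WC(x)=\frac1{4\pi|x|}.
\]
We fix $M,R\ge2$, $T>0$, and a real radial function $g\in C_c^\infty(B_1)$ with $\|g\|_2=1$. Constants $C,c>0$ depend only on $M,R,T,g$.

\begin{assumption}\label{A1}
$A\in C^1$ and $\|\nabla A\|_{W^{1,\infty}}\le M\beta$.
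\end{assumption}
\begin{assumption}\label{A2}
$V\in C^1$, $V\ge-M$ and $|\nabla V(0)|+\|\nabla^2V\|_\infty\le M$.
\end{assumption}
\begin{assumption}\label{A3}
$W$ is real and even, and $W=W_0+\WC*\nu_0$ for a signed measure $\nu_0$, with $\|W_0\|_{W^{2,\infty}}+|\nu_0|(\R^3)\le M$.
\end{assumption}

The potentials of \cite{CS} are covered by $\beta=1$, $\nu_0=0$. Assumption \ref{A3} also admits $\pm|x|^{-s}$ for $0<s\le1$ and the Yukawa potential. It implies that $W\in L^2+L^\infty$, and that $|\nabla W|$ and $|\Delta W|$ have mass at most $C$ on every unit ball. We define $H$ as a form sum, which the diamagnetic inequality permits.

Let $g_\ell=\ell^{-3/2}g(\cdot/\ell)$, and let $G(q)$ be the symmetric part of $\nabla A(q)$. For $z=(q,v)$ and $y=x-q$, define the coherent state
\[
\psi_z(x)=g_\ell(y)\,e^{i\vartheta_z(x)/\hbar},\qquad \vartheta_z(x)=(v-A(q))\cdot y-\tfrac12\,y\cdot G(q)y .
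\]
Compared with the velocity-shifted states of \cite{CS}, the width is the magnetic length and the phase has a quadratic term. The $N$-particle Husimi measure is the probability density
\[
\hus^{(N)}_t(z_1,\dots,z_N)=(2\pi\hbar)^{-3N}\,|\langle\psi_{z_1}\otimes\dots\otimes\psi_{z_N},\Psi_t\rangle|^2 .
\]
Its marginals are denoted by $\hus^{(k)}_t$. Let $\mu_t=N^{-1}\sum_j\delta_{z_j}$ be the empirical measure of a configuration with law $\hus^{(N)}_t$, and let $\EE$ be the corresponding expectation. We use the distance
\[
d(\mu,\mu')=\sup\Big\{\int\varphi\,d(\mu-\mu'):\ |\varphi|\le1,\ \Lip\varphi\le1\Big\}.
\]

A solution of \eqref{eq:V} on $[0,T]$ is \emph{admissible} if it is a weakly continuous curve of probability densities that solves the equation in distributions, is bounded by $M$, and is supported in the ball of radius $R-1$. The initial error $\cI_N\ge0$ is defined by
\begin{equation}\label{eq:I}
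\cI_N^2=\EE\int_{|p|\le N^{1/6}}\Big|\int e^{-ip\cdot z}(\mu_0-f_0)(dz)\Big|^2\frac{dp}{1+|p|^2}+\EE\,\mu_0(\{|z|>R\}).
\end{equation}
It depends on the state only through $\hus_0^{(2)}$.

\begin{theorem}[Convergence to the Magnetic Vlasov Equation]\label{thm:1}
Let \ref{A1}--\ref{A3} hold and let $\|\nabla B\|_\infty\le M$. Let $f$ be an admissible solution of \eqref{eq:V}, let $\Psi_0$ be any normalized antisymmetric state, and put $\varepsilon=\cI_N+\sqrt{\hbar\beta}$. Then, for $t\in[0,T]$:
\begin{enumerate}
\item[(i)] $\EE\,d(\mu_t,f_t)^2\le C\varepsilon^2$, provided $\sup_{s\le T}\|\nabla E_s\|_\infty\le M$;
\item[(ii)] $\EE\,d(\mu_t,f_t)^2\le C\varepsilon^2\exp\big(C\sqrt{|\log\varepsilon|}\big)$ in general.
\end{enumerate}
Moreover, $d(\hus^{(k)}_t,f_t^{\otimes k})\le k\,\EE\,d(\mu_t,f_t)+k^2/N$ for $1\le k\le N$.
\end{theorem}

The next statement contains \cite[Thm.~1.1]{CS}. It drops the energy and moment bounds assumed there, and requires initial factorization only for $k=2$.

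\begin{corollary}\label{cor}
In Theorem \ref{thm:1}, let $\beta=1$ and let $A,V,W,f$ be independent of $N$. Let $\tilde\hus^{(k)}_t$ be the Husimi measures built from the states $\hbar^{-3/4}h((x-q)/\sqrt\hbar)\,e^{i(v-A(q))\cdot x/\hbar}$ of \cite{CS}, for any normalized $h\in L^2$. If $\tilde\hus^{(2)}_0\to f_0^{\otimes2}$ narrowly, then $\cI_N\to0$ and $\tilde\hus_t^{(k)}\rightharpoonup f_t^{\otimes k}$ weakly in $L^1$ for all $k$ and $t\le T$. If $h$ is a Schwartz function, then in case (i)
\[
d(\tilde\hus_t^{(k)},f_t^{\otimes k})\le C_{k,h}\,(\cI_N+N^{-1/6}).
\]
\end{corollary}

Theorem \ref{thm:1} allows a large field with a bounded gradient. We now let the gradient be large as well.

\begin{assumption}\label{A4}
$B=\beta b$, where $\|b\|_{W^{3,\infty}}\le M$ and $|b|\ge1/M$.
\end{assumption}

Put $\mathbf n=b/|b|$ and forget the angle of gyration through the map
\[
\kappa(q,v)=(q,v_\parallel,\mathcal E)=\big(q,\ v\cdot\mathbf n(q),\ \tfrac12|v|^2\big)\in\R^5 .
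\]
The guiding-centre Vlasov equation, with datum $\bar f_0=\kappa_\#f_0$, is
\begin{equation}\label{eq:GC}
\partial_t\bar f+\nabla\cdot(\bar X\bar f)=0,\qquad
\bar X=\Big(v_\parallel\mathbf n,\ \big(\mathcal E-\tfrac12v_\parallel^2\big)\nabla\cdot\mathbf n+\mathbf n\cdot F,\ v_\parallel\,\mathbf n\cdot F\Big).
\end{equation}
Here $F=-\nabla V-E_t$, $E_t=\nabla W*\rho_t$ and $\rho_t=\iint\bar f_t\,dv_\parallel\,d\mathcal E$. Admissible solutions are defined as before.

\begin{theorem}[Strong Non-Uniform Fields]\label{thm:2}
Let \ref{A1}--\ref{A4} hold, and let $f_0\le M$ be a probability density supported in $\{|z|\le R-1\}$. Let $\bar f$ be an admissible solution of \eqref{eq:GC} whose force $E$ is $M$-Lipschitz in $(t,q)$. For every normalized antisymmetric $\Psi_0$ and $t\in[0,T]$,
\[
\EE\,d(\kappa_\#\mu_t,\bar f_t)^2\le C\big(\cI_N^2+\hbar\beta+\beta^{-2}\big).
\]
The same bound holds with $\kappa_\#f_t$ in place of $\bar f_t$, for every admissible solution $f$ of \eqref{eq:V} with datum $f_0$.
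\end{theorem}

The classical solutions required by these theorems exist.

\begin{proposition}[Classical Solutions]\label{prop:ex}
Let \ref{A1}--\ref{A3} hold, and let $f_0$ be a bounded, compactly supported probability density. The following hold after enlarging $M$ and $R$, independently of $\beta$.
\begin{enumerate}
\item[(a)] Equation \eqref{eq:V} has an admissible solution for some $T>0$ independent of $\beta$, and for every $T$ if $\nu_0=0$.
\item[(b)] Under \ref{A4}, equation \eqref{eq:GC} has an admissible solution for every $T$.
\item[(c)] In the settings of Theorems \ref{thm:1} and \ref{thm:2}, the Lipschitz hypotheses on $E$ hold if $\nu_0=0$ or if $f_0$ is H\"older continuous.
\end{enumerate}
\end{proposition}

For $W=\pm|x|^{-1}$, $V=0$, a bounded field $B\in C^1$ and $0\le f_0\in C_c^1$, Wu \cite[Thm.~1.3]{Wu} proves that \eqref{eq:V} has a global solution in $C^1_c([0,T]\times\R^6)$ for every $T$. For such data and a fixed field, Theorem \ref{thm:1}(i) therefore applies on every bounded time interval.

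\paragraph{Discussion of the initial data and of the rate.} The error $\sqrt{\hbar\beta}$ is attained and cannot be lowered.

\begin{proposition}[Optimality]\label{prop:opt}
Let \ref{A1} hold.
\begin{enumerate}
\item[(a)] For every probability density $f_0\le(2\pi)^{-3}$ supported in $\{|z|\le R-1\}$, there is a Slater determinant with $\cI_N\le C\sqrt{\hbar\beta}$.
\item[(b)] For every empirical measure $\mu$ of $N$ points and every probability density $f\le M$ on $\R^6$, $d(\mu,f)\ge cN^{-1/6}$.
\item[(c)] Let $B=(0,0,\beta)$ and $V=W=0$. For a suitable $R$ and all $N,\beta$, there is a datum as in (a) such that $\EE\,d(\mu_t,f_t)\ge d(\hus_t^{(1)},f_t)\ge c\sqrt{\hbar\beta}$ for all states and all $t$.
\item[(d)] If $\inf_N\hbar\beta>0$, no sequence of measures $\hus^{(1)}$ converges narrowly to a compactly supported probability measure.
\end{enumerate}
\end{proposition}

Thus, for a fixed field, $N^{-1/6}$ is the exact order of the best achievable $\EE\,d(\mu_t,f_t)$ for every datum in (a) covered by Theorem \ref{thm:1}(i). For growing fields, $\sqrt{\hbar\beta}$ is optimal in the worst case over the data. Parts (c) and (d) concern our Husimi measures, whose velocity resolution $\sigma$ matches the uncertainty imposed by $[\Pi_1,\Pi_2]=-i\hbar B_3$.

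We do not treat the regime $\hbar\beta\sim1$, where Landau levels survive in the limit. We also do not know whether the exponential factor in Theorem \ref{thm:1}(ii) is necessary.

\subsection{Proof Strategy}
The \textbf{first step} is an evolution equation for an operator-valued Husimi density $w(z)$, a form of the quantum empirical measure of Golse and Paul \cite{GP}. As in \cite{CLL,CS}, it is a transport equation with remainders. Rotational symmetry of the coherent states removes a remainder of size $\beta\sigma$. An explicit separation of variables in $\WC(x)-\WC(x')$ puts singular potentials in divergence form.

The \textbf{second step} bounds the remainders by an $H^{-1}$ norm of $w-f$ and the fraction of particles outside a growing ball in phase space. The role of $H^{-1}$ for bounded densities comes from Loeper \cite{Lo}. Here boundedness is supplied by the Pauli principle, in the trace-norm form used in \cite{BPS,PRSS}. Counting the particles outside a good set is in the spirit of Pickl \cite{Pi}.

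The \textbf{third step} is Gr\"onwall's inequality for the sum of these two quantities. For Theorem \ref{thm:1}(ii) we use the anisotropic scaling of \cite{LP,Ia}. For Theorem \ref{thm:2} we use the first-order corrector of classical averaging theory \cite{Bo,FR}.

\subsection{Organization of the Paper}
Sections \ref{sec:2}, \ref{sec:3} and \ref{sec:4} carry out the three steps. Section \ref{sec:5} constructs the corrector and completes the proof of Theorem \ref{thm:2}. Appendix \ref{app:A} proves Proposition \ref{prop:opt}. Appendix \ref{app:B} proves Corollary \ref{cor} and Proposition \ref{prop:ex}.

\section{The Evolution Equation for the Husimi Operator}\label{sec:2}

\subsection{Coherent States}
Put $c_0=(2\pi)^{-3}$, $\theta=g_\ell^2$ and $P_z=|\psi_z\rangle\langle\psi_z|$. Let $a_z$ be the annihilation operator of $\psi_z$. For a one-body operator $O$, we write $O_j$ for its action on $x_j$ and $\dG(O)=\sum_jO_j$. Define
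\[
\Op(\varphi)=c_0N\int\varphi(z)P_z\,dz,\qquad w(z)=c_0\,a_z^*a_z=c_0\,\dG(P_z).
\]
By Plancherel's theorem, $c_0N\int P_z\,dv$ is multiplication by $\theta(x-q)$. Hence $\Op(1)=1$, and $\Op(\varphi)=\varphi*\theta$ if $\varphi$ depends only on $q$. Also $\int\varphi w\,dz=N^{-1}\dG(\Op\varphi)$ and $\langle\Psi_t,w\Psi_t\rangle=\hus_t^{(1)}$.

We use the Pauli principle in the following form. If $\Phi$ is antisymmetric in $N'$ of its variables, including $x_j$, then
\begin{equation}\label{eq:Pauli}
N'\,\|\langle e|_j\Phi\|^2\le\|e\|^2\|\Phi\|^2 .
\end{equation}
The remaining variables may be frozen. On Fock space this gives $\|\dG(O)\|\le\|O\|_{\tr}$ and $0\le w\le c_0$. In particular, $\int\|w\Psi\|^2dz\le c_0$ for a normalized antisymmetric $\Psi$.

\begin{lemma}\label{lem:prod}
We have
\begin{equation}\label{eq:ov}
|\langle\psi_z,\psi_{z'}\rangle|\le C\,\one_{|q-q'|\le2\ell}\,\big(1+|v-v'|/\sigma\big)^{-5}.
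\end{equation}
For bounded Lipschitz functions $\varphi,\varphi'$,
\begin{equation}\label{eq:prod}
\|\Op(\varphi\varphi')-\Op(\varphi)\Op(\varphi')\|\le C\sigma^2\Lip\varphi\,\Lip\varphi' .
\end{equation}
\end{lemma}
\begin{proof}
On the common support, $\vartheta_z-\vartheta_{z'}-(v-v')\cdot x$ is a quadratic polynomial with gradient $O(\beta\ell)$ and Hessian $O(\beta)$. After division by $\hbar$, its derivatives in the variable $x/\ell$ are bounded. Five integrations by parts give \eqref{eq:ov}.

Let $\mathcal U\psi(z)=(c_0N)^{1/2}\langle\psi_z,\psi\rangle$. This is an isometry into $L^2(\R^6)$, and $\Op(\varphi)=\mathcal U^*\varphi\,\mathcal U$. With $\mathbb P=\mathcal U\mathcal U^*$, the operator in \eqref{eq:prod} equals $\mathcal U^*[\mathbb P,\varphi](1-\mathbb P)[\varphi',\mathbb P]\,\mathcal U$. Schur's test and \eqref{eq:ov} give $\|[\varphi,\mathbb P]\|\le C\sigma\Lip\varphi$.
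\end{proof}

Let $\Omega\subset\R^6$ be a fixed ball, to be chosen in Section \ref{sec:3}. A family $(O_z)_{z\in\Omega}$ of one-body operators is called $\cO(\gamma)$ if
\begin{equation}\label{eq:O}
O_z=\int\varrho(d\omega)\,|e_{\omega,z}\rangle\langle e'_{\omega,z}|,\qquad \|e_{\omega,z}\|,\|e'_{\omega,z}\|\le1,\qquad \int_\Omega|e_{\omega,z}\rangle\langle e_{\omega,z}|\,dz\le(2\pi\hbar)^3,
\end{equation}
for a positive measure $\varrho$ of mass at most $C\gamma$. By Plancherel's theorem, the last condition holds if $e_{\omega,z}(x)=u(q,x)e^{iv\cdot x/\hbar}$ with $|u(q,x)|\le u_\omega(x-q)$ and $\|u_\omega\|_2\le1$. The class is stable under multiplication by bounded functions of $z$, and under right multiplication by uniformly bounded operators.

\subsection{Potentials in Divergence Form}
\begin{lemma}\label{lem:flux}
There are families $P_{z,\xi}=\cO(1)$, uniformly in $|\xi|\le2$, with $\int P_{z,\xi}\,d\xi=P_z$. There are also a positive measure $\varrho$ of mass at most $C\ell$, and functions $u_\omega:\R^3\to\R^3$, $u'_\omega:\R^3\to\R$ of unit $L^2$ norm supported in $B_{4\ell}$, with the following property. If $U\in L^1_{\rm loc}$ and $\nu=-\Delta U$ is a Radon measure, then $\ih[U,P_z]=\nabla_v\cdot J_z[U]$, where
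\begin{equation}\label{eq:J}
J_z[U]=\int_{|\xi|\le2}(\nabla U*\theta)(q+\ell\xi)\,P_{z,\xi}\,d\xi+\iint\nu(da)\,\varrho(d\omega)\,u_\omega(\cdot-a)\,P_z\,u'_\omega(\cdot-a).
\end{equation}
If $\|\nabla^2U\|_\infty\le L$, then $J_z[U]=\nabla U(q)P_z+\cO(L\ell)$, even if $U$ depends on $q$.
\end{lemma}
\begin{proof}
The kernel $P_z(x,x')$ vanishes unless $y=x-q$ and $y'=x'-q$ lie in $B_\ell$, and $\nabla_vP_z=\ih(x-x')P_z$. So it suffices to write $U(x)-U(x')$ as $(x-x')$ dotted with a suitable kernel independent of $v$.

By Newton's theorem, $U_0=\WC-\WC*\theta*\theta$ is supported in $\overline B_{2\ell}$. Moreover $U=U*\theta*\theta+U_0*\nu$. For the first summand, integration along the segment gives the first term of \eqref{eq:J}, with
\[
P_{z,\xi}(x,x')=P_z(x,x')\int_0^1g^2\Big(\frac{sy+(1-s)y'}{\ell}-\xi\Big)ds .
\]
Fourier inversion of $g^2$ shows that $P_{z,\xi}=\cO(1)$.

For the second summand we use the identity
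\[
\frac1{|x|}-\frac1{|x'|}=-\frac{(x-x')\cdot(x+x')}{|x||x'|(|x|+|x'|)}
=-(x-x')\cdot\int_0^\infty\Big(\frac{x}{|x|}\frac1{|x'|}+\frac1{|x|}\frac{x'}{|x'|}\Big)e^{-\tau|x|}e^{-\tau|x'|}\,d\tau .
\]
The function $U_0$ is a superposition of translates of $\WC$ by at most $2\ell$, with weights of total variation $2$. For $|x-x'|\le2\ell$, the difference $U_0(x)-U_0(x')$ vanishes unless $x,x'\in B_{4\ell}$. We may therefore multiply each factor by $\one_{B_{4\ell}}$. After normalizing the factors, the total mass is at most
\[
C\int_0^\infty\|e^{-\tau|x|}\|_{L^2(B_{6\ell})}\,\big\||x|^{-1}\big\|_{L^2(B_{6\ell})}\,d\tau\le C\ell^{1/2}\int_0^\infty\min(\ell,\tau^{-1})^{3/2}d\tau\le C\ell .
\]
This proves \eqref{eq:J}.

For the last claim, use $|(\nabla U*\theta)(q+\ell\xi)-\nabla U(q)|\le CL\ell$ in the first term. In the second, substitute $a=q+\ell\xi$ with $|\xi|\le5$. The vector $\ell^{3/2}u_\omega(x-a)\psi_z(x)$ is then dominated by $C|u_\omega(y-\ell\xi)|$, as required for \eqref{eq:O}.
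\end{proof}

\subsection{The Magnetic Kinetic Term}
\begin{proposition}\label{prop:evol}
Let $\tilde E(q)$ be a bounded vector field and $X=(v,\,-v\times B-\nabla V-\tilde E)$. In distributions on $\Omega$,
\begin{equation}\label{eq:evol}
\ih[H,P_{z,1}]=-X\cdot\nabla_zP_{z,1}+\nabla_z\cdot\cO(\sigma)_1+\cO(\sigma)_1+\nabla_v\cdot\cR_z,
\end{equation}
where $\cR_z=N^{-1}\sum_{j\ge2}J_z[W(\cdot-x_j)]_1-\tilde E(q)P_{z,1}$.
\end{proposition}
\begin{proof}
Lemma \ref{lem:flux} handles $V$ and $W$. It remains to compute $\ih[\frac12\Pi^2,P_z]$. Write $P=P_z$, $B=B(q)$, $r=y-y'$ and $\bar y=(y+y')/2$. The kernel of $P$ is $\mathsf g\,\mathsf p$, where $\mathsf g(\bar y,r)=g_\ell(y)g_\ell(y')$ and $\mathsf p=e^{i(\vartheta_z(x)-\vartheta_z(x'))/\hbar}$. Differentiating the phase gives
\begin{equation}\label{eq:ph}
\nabla_x\vartheta_z+A(x)=v-\tfrac12y\times B-Q_1,\qquad \nabla_q\vartheta_z-A(q)=-v-\tfrac12y\times B-Q_2 .
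\end{equation}
Here $Q_1=A(q)+(y\cdot\nabla)A(q)-A(x)$ and $(Q_2)_a=\frac12y\cdot\partial_aG(q)y$. Both satisfy $|\nabla_x^jQ_i|\le C\beta|y|^{2-j}$ for $j\le2$.

Put $Q=Q_1+Q_2$ and $\mathbf c=y\times B+Q$. Adding the two identities gives $(\Pi-i\hbar\nabla_q)\psi_z=(A(q)-\mathbf c)\psi_z$, and hence $\ih[\Pi,P]=-\nabla_qP-\ih[\mathbf c,P]$. The first identity also gives $\frac12\{\Pi,P\}=vP+S$, with kernel
\[
S=-i\hbar(\nabla_r\mathsf g)\,\mathsf p-\tfrac12(\bar y\times B)P-\tfrac12\big(Q_1(x)+Q_1(x')\big)P=\cO(\sigma).
\]
Using $[\Pi_a^2,P]=\{\Pi_a,[\Pi_a,P]\}$ and $\sum_a[\mathbf c_a,\Pi_a]=i\hbar\nabla_x\cdot Q$, we obtain
\[
\ih[\tfrac12\Pi^2,P]=-v\cdot\nabla_qP-\nabla_q\cdot S-\ih\sum_a[\mathbf c_a,\,v_aP+S_a]-\tfrac12\{\nabla_x\cdot Q,P\}.
\]
The last term is $\cO(\beta\ell)=\cO(\sigma)$. The commutator splits into four parts:
\begin{enumerate}
\item $-\ih(r\times B)\cdot v\,P=(v\times B)\cdot\nabla_vP$, which is the Lorentz term.
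\item $-\ih\sum_av_a[Q_a,P]=-\sum_av_a\nabla_v\cdot J_z[Q_a]=\nabla_v\cdot\cO(\sigma)+\cO(\sigma)$, by Lemma \ref{lem:flux} and $\nabla_xQ(q)=0$.
\item $-\ih\sum_a[Q_a,S_a]=\cO(\beta\ell^2\sigma/\hbar)=\cO(\sigma)$.
\item $-\ih(r\times B)\cdot S$, whose size is a priori $\beta$.
\end{enumerate}
For the fourth part, note that $\mathsf g$ is invariant under simultaneous rotations of $\bar y$ and $r$, because $g$ is radial. Thus $(r\times B)\cdot\nabla_r\mathsf g=-(\bar y\times B)\cdot\nabla_{\bar y}\mathsf g$, and
\[
-\ih(r\times B)\cdot S=(\bar y\times B)\cdot\Big((\nabla_{\bar y}\mathsf g)\,\mathsf p+\tfrac{i}{2\hbar}(r\times B)P\Big)+\cO(\beta^2\ell^3/\hbar).
\]
By \eqref{eq:ph}, the large bracket equals $-\nabla_qP-\ih(Q_2(x)-Q_2(x'))P$. Now $\beta^2\ell^3/\hbar=\sigma$ and $|\nabla_q\cdot(\bar y\times B(q))|\le C\beta\ell$. The fourth part is therefore
\[
-\nabla_q\cdot\big((\bar y\times B)P\big)+\cO(\sigma)=\nabla_q\cdot\cO(\sigma)+\cO(\sigma).\qedhere
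\]
\end{proof}

Since $\psi_z\in C_c^\infty$ and $W\in L^2+L^\infty$, the operator $P_{z,1}$ preserves the form domain of $H$, and $[H,P_{z,1}]$ is bounded, locally uniformly in $z$. The time derivatives below are therefore justified for every $\Psi_0\in L^2$.

\section{Remainder Bounding Framework}\label{sec:3}

\subsection{The Functional}
We treat both theorems together. In both, $E_t$ is bounded and log-Lipschitz, since $\rho_t$ is a bounded probability density. We may assume $\varepsilon\le1/2$ in Theorem \ref{thm:1} and $\beta$ large in Theorem \ref{thm:2}, because $d\le2$.

\emph{Case I (Theorem \ref{thm:1}).} Put $n=6$, $\kappa=\kappa_t=\mathrm{id}$, $\bar f=f$ and $\bar X=X$. For (i), put $\tilde E=E$, $\lambda=1$ and $\delta=0$. For (ii), let $\tilde E$ be the mollification of $E$ at scale $\varepsilon^2$, and put $\lambda^2=1+|\log\varepsilon|$ and $\delta=\varepsilon$.

\emph{Case II (Theorem \ref{thm:2}).} Put $n=5$, $\tilde E=E$, $\lambda=1$ and $\delta=1/\beta$. The map $\kappa_t$ is the correction of $\kappa$ given by Lemma \ref{lem:corr}.

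In both cases,
\begin{equation}\label{eq:E}
\|\tilde E\|_\infty\le C,\qquad\|\tilde E-E\|_\infty\le C\delta,\qquad\|\nabla\tilde E\|_\infty\le C\lambda^2 .
\end{equation}
The magnetic force does no work, so $z\cdot X\le K|z|^2$ for $|z|\ge1$, with $K$ independent of $\beta$. Let $\eta_*$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\eta=\eta_t(z)=\eta_*(e^{-Kt}|z|/R)$. Then
\begin{equation}\label{eq:super}
\varsigma:=(\partial_t+X\cdot\nabla)\eta\le0,\qquad \Lip\varsigma\le C\lambda^2 .
\end{equation}
Let $R_1=2Re^{KT}$, $R_2=2R_1+2$ and $\Omega=\{|z|<2R_1\}$. Choose a radial $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ on $\{|z|\le R_1\}$. Thus $\eta=1$ on the support of $1-\chi$.

The maps $\kappa_t:\Omega\to\R^n$ are $C$-Lipschitz in $(t,z)$ and satisfy
\begin{equation}\label{eq:kap}
\begin{gathered}
(\kappa_t)_\#(\one_\Omega\,dz)\le C\,d\zeta,\qquad \|\varphi\circ\kappa_t-\varphi\circ\kappa\|_{L^2(\Omega)}\le C\delta\|\nabla\varphi\|_2,\\
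|\kappa_t-\kappa|+|(\partial_t+X\cdot\nabla)\kappa_t-\bar X\circ\kappa_t|\le C\delta .
\end{gathered}
\end{equation}
This is trivial in Case I, and is Lemma \ref{lem:corr} in Case II.

Write $\zeta=(q,\zeta')\in\R^n$ and $\mathcal L=1-\lambda^{-2}\Delta_q-\Delta_{\zeta'}$. Let $\cH$ be the space $H^1(\R^n;L^2(\R^{3N}))$ with norm $\|\mathcal L^{1/2}\varphi\|_2$, and let $\cH'$ be its dual. The kernel $\mathcal G$ of $\mathcal L^{-1}$ satisfies $\|\mathcal G\|_1+\|\nabla_{\zeta'}\mathcal G\|_1+\lambda^{-1}\|\nabla_q\mathcal G\|_1\le C$. Define the operator-valued functions
\[
D=(\kappa_t)_\#(\chi w)-\bar f_t,\qquad\phi=\mathcal G*D,\qquad\tilde\phi=\chi\cdot(\phi\circ\kappa_t).
\]
By \eqref{eq:kap}, $D$ is bounded by $C$ and supported in a fixed ball. With $\Psi=\Psi_t$ and $\hat\eta=\Op(\eta_t)$, our functional is
\[
\cF=\cD+m,\qquad \cD=\|D\Psi\|_{\cH'}^2=\|\phi\Psi\|_\cH^2,\qquad m=\|\hat\eta_1\Psi\|^2 .
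\]
From \eqref{eq:kap} and \eqref{eq:prod},
\begin{gather}
\|\tilde\phi\Psi\|_2+\|\nabla_v\tilde\phi\,\Psi\|_2+\lambda^{-1}\|\nabla_q\tilde\phi\,\Psi\|_2\le C\sqrt\cD,\label{eq:phi}\\
c_0\int\eta^2\|a_z\Psi\|^2dz\le m+C\sigma^2 .\label{eq:out}
\end{gather}

\begin{lemma}\label{lem:aux}
\begin{enumerate}
\item[(a)] The operator $\mathsf E(x)=\int\chi(z')\nabla W(x-q')w(z')\,dz'$ satisfies
\[
\int_{|x|\le R_2}\|(\mathsf E(x)-E_t(x))\Psi\|^2dx\le C(\cD+\delta^2).
\]
\item[(b)] Let $0\le\mathsf k\le C\ell^{-3}$ have integral at most $C$ on every unit ball of $\R^3$. If $Y=1$ or $Y$ is a component of $\nabla_v\tilde\phi$, then
\[
\int_\Omega dz\int dz'\,(1-\chi(z'))\,\mathsf k(q-q')\,\|a_{z'}Y(z)\Psi\|^2\le C(m+\sigma^2).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $h$ be a vector-valued $L^2$ function on $B_{R_2}$. Convolution with $\nabla^2\WC$ is bounded on $L^2$, so by \ref{A3} the function $q\mapsto\int\nabla W(x-q)\cdot h(x)\,dx$ has local $H^1$ norm at most $C\|h\|_2$. Multiply it by a fixed cutoff in $\zeta$ that equals one on $\kappa(\Omega)\cup\kappa_t(\Omega)\cup\operatorname{supp}\bar f_t$, and call the result $\varphi$. Then
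\[
\int\langle h,(\mathsf E-E_t)\Psi\rangle\,dx=\int\langle\varphi,D\Psi\rangle\,d\zeta+\int\chi\,\langle\varphi\circ\kappa-\varphi\circ\kappa_t,w\Psi\rangle\,dz .
\]
By \eqref{eq:kap}, this is at most $C\|h\|_2(\sqrt\cD+\delta)$ in modulus.

(b) By \eqref{eq:kap} and the bounds on $\mathcal G$, we can write $Y(z)=y_0(z)+\int y_1(z,z'')w(z'')\,dz''$ with scalar functions satisfying $|y_0|+\int|y_1|\,dz''\le C$. So $\|Y(z)\|\le C$ on Fock space. Since $[a_{z'},w(z'')]=c_0\langle\psi_{z'},\psi_{z''}\rangle a_{z''}$, the bound \eqref{eq:ov} gives
\[
\int\|[a_{z'},Y(z)]\|^2dz'\le C\int\|[a_{z'},Y(z)]\|\,dz'\le C\hbar^3 .
\]
Now use $\|a_{z'}Y\Psi\|^2\le C\|a_{z'}\Psi\|^2+2\|[a_{z'},Y]\|^2$. The first term contributes $C(m+\sigma^2)$ by \eqref{eq:out}. The second contributes $C\ell^{-3}\hbar^3=C\sigma^3$.
\end{proof}

\subsection{The Master Bound}
We pair the remainders with two kinds of families $\Phi(z)$, $z\in\Omega$.
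\begin{itemize}
\item Type A: $\Phi(z)=Y(z)\Psi$, where $Y$ is a component of $\nabla_v\tilde\phi$.
\item Type B: $\Phi(z)=Y(z)\hat\eta_1\Psi$, where $Y$ is a scalar function with $|Y|\le C$.
\end{itemize}
Let $O_z=\cO(\gamma)$, and let $\Phi'(z)$ be antisymmetric. Then
\begin{equation}\label{eq:basic}
N\int_\Omega|\langle\Phi,O_{z,1}\Phi'\rangle|\,dz\le C\gamma\,\|\Phi'\|_{L^2(\Omega)}\times
\begin{cases}\|\Phi\|_{L^2(\Omega)}&\text{if $\Phi$ is antisymmetric},\\ \sqrt m&\text{if $\Phi$ is of type B}.\end{cases}
\end{equation}
To see this, insert \eqref{eq:O} and apply Cauchy--Schwarz. Use \eqref{eq:Pauli} for each antisymmetric factor. For type B, use the last condition in \eqref{eq:O} and $N\hbar^3=1$.

\begin{proposition}[Interaction Remainder]\label{prop:master}
For $\Phi$ of type A or B, and each component of $\cR_z$,
\[
N\Big|\int_\Omega\langle\Phi(z),\cR_z\Psi\rangle\,dz\Big|\le C\cF+C\lambda^4(\sigma^2+\delta^2).
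\]
\end{proposition}
\begin{proof}
Put $q_\xi=q+\ell\xi$ and $F_\xi(z')=\nabla W(q_\xi-q')$. Then $(\nabla W*\theta)(q_\xi-x_j)=\Op(F_\xi)_j$. Split $F_\xi=\chi F_\xi+(1-\chi)F_\xi$, and add and subtract the term $j=1$ in the first part. By \eqref{eq:J}, $\cR_z$ is the sum of
\begin{align*}
\cR^{\rm sm}&=\int P_{z,\xi,1}\big(E(q_\xi)-\tilde E(q)-N^{-1}\Op(\chi F_\xi)_1\big)\,d\xi,\\
\cR^{\rm fl}&=\int P_{z,\xi,1}\,(\mathsf E-E)(q_\xi)\,d\xi,\\
\cR^{\rm out}&=\frac1N\sum_{j\ge2}\int P_{z,\xi,1}\Op((1-\chi)F_\xi)_j\,d\xi,\\
\cR^{\rm near}&=\frac1N\sum_{j\ge2}\iint\nu(da)\,\varrho(d\omega)\,u_\omega^{ja}\,P_{z,1}\,{u'}^{ja}_\omega .
\end{align*}
Here $\nu=-\Delta W$ and $u^{ja}=u(x_1-x_j-a)$.

\emph{The smooth and fluctuation terms.} We have $\|\Op(\chi F_\xi)\|\le C\||\nabla W|*\theta\|_\infty\le C\ell^{-3}$ and $N^{-1}\ell^{-3}=\sigma^3$. By \eqref{eq:E}, $\cR^{\rm sm}=\cO(\lambda^2\sigma+\delta)$. By \eqref{eq:basic} and \eqref{eq:phi}, it contributes at most $C(\lambda^2\sigma+\delta)\sqrt\cF$. By \eqref{eq:basic} and Lemma \ref{lem:aux}(a), $\cR^{\rm fl}$ contributes at most $C(\sqrt\cD+\delta)\sqrt\cF$.

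\emph{The outer term.} For type A, the contribution is
\[
c_0\int_\Omega dz\int d\xi\int dz'\,(1-\chi(z'))F_\xi(z')\,\big\langle a_{z'}Y(z)\Psi,\ \dG(P_{z,\xi})\,a_{z'}\Psi\big\rangle .
\]
For type B, the inner product is replaced by $Y(z)\langle a_{z'}\Psi,\dG(\hat\eta P_{z,\xi})a_{z'}\Psi\rangle$. Both second-quantized operators have norm at most $C$. Apply Lemma \ref{lem:aux}(b) with $\mathsf k(x)=\int_{|\xi|\le2}|\nabla W(x+\ell\xi)|\,d\xi$. The contribution is at most $C(m+\sigma^2)$.

\emph{The near term.} For real $u$ supported in $B_{4\ell}$ with $\|u\|_2\le1$, define the seminorm
\[
\mathfrak n_u(\Phi)^2=(N-1)\int_\Omega dz\int|\nu|(da)\,\|P_{z,1}u^{2a}\Phi(z)\|^2 .
\]
By symmetry in $x_2,\dots,x_N$ and Cauchy--Schwarz, the contribution is at most $\int\varrho(d\omega)\,\mathfrak n_{u_\omega}(\Phi)\,\mathfrak n_{u'_\omega}(\Psi)$. Since $\varrho$ has mass at most $C\ell\le C\sigma$, it suffices to prove
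\begin{equation}\label{eq:n}
\mathfrak n_u(\Psi)\le C,\qquad\mathfrak n_u(\Phi)^2\le C(\cF+\sigma^2).
\end{equation}

Put $\mathsf k_r(x)=\ell^{-3}|\nu|(\overline B_{r\ell}(x))$. For $r\le6$, this function satisfies the hypotheses of Lemma \ref{lem:aux}(b). Note that $\|u(\cdot-x_2-a)\psi_z\|^2\le C\ell^{-3}\one_{|q-x_2-a|\le5\ell}$. Let $\Phi'$ be antisymmetric in all variables except $x_2$, and let $\|O\|\le1$. Freezing $x_2$ and applying \eqref{eq:Pauli} to $x_1$ gives
\begin{equation}\label{eq:freeze}
(N-1)\int|\nu|(da)\,\|P_{z,1}u^{2a}O_1\Phi'\|^2\le C\langle\Phi',\mathsf k_5(q-x_2)\Phi'\rangle .
\end{equation}
With $\Phi'=\Psi$ and $O=1$, integration over $\Omega$ gives the first bound in \eqref{eq:n}.

For type A, take $\Phi'=\Phi(z)$ and use $\mathsf k_5\le\mathsf k_6*\theta$. The right side of \eqref{eq:freeze} is at most
\[
C\int\mathsf k_6(q-q')\,\|a_{z'}\Phi(z)\|^2dz' .
\]
The part with weight $\chi(z')$ is at most $C\|\Phi(z)\|^2$, whose integral is at most $C\cD$. The part with weight $1-\chi(z')$ is covered by Lemma \ref{lem:aux}(b).

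For type B, write $\hat\eta_1\Psi=\hat\eta_1\hat\eta_2\Psi+(1-\hat\eta)_2\hat\eta_1\Psi$. For the first summand, \eqref{eq:freeze} with $O=\hat\eta$ and $\Phi'=\hat\eta_2\Psi$ gives the bound $Cm$. For the second, we apply the Pauli principle to the other particle. Since $N\int_\Omega P_z\,dz\le C\one_{|x|\le R_2}$, its contribution to $\mathfrak n_u^2$ is at most
\[
C\int|\nu|(da)\,\big\|\one_{|x_1|\le R_2}\,u^{2a}(1-\hat\eta)_2\,\hat\eta_1\Psi\big\|^2 .
\]
Freeze $x_1$, with $|x_1|\le R_2$. The function $\hat\eta_1\Psi$ is antisymmetric in $x_2,\dots,x_N$. We have $(1-\hat\eta)^2\le\Op(1-\eta)$, and the kernel of $\Op(1-\eta)$ is at most $CN\one_{|x|\le R_2}$ on the diagonal. Therefore
\[
\tr\big[(1-\hat\eta)\,u(x_1-\cdot-a)^2\,(1-\hat\eta)\big]\le CN\,\one_{|a|\le2R_2+4}.
\]
By \eqref{eq:Pauli}, the contribution is at most $C\|\hat\eta_1\Psi\|^2=Cm$. This proves \eqref{eq:n}.
\end{proof}

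\section{Convergence to the Magnetic Vlasov Equation}\label{sec:4}

\subsection{The Differential Inequality}
\begin{proposition}\label{prop:gr}
In both cases, $\cF'\le C\lambda\cF+C\lambda^4(\sigma^2+\delta^2)$ for almost every $t\in[0,T]$.
\end{proposition}
\begin{proof}
\emph{The derivative of $m$.} We have $m'=2\re\langle\hat\eta_1\Psi,(\partial_t\hat\eta_1+\ih[H,\hat\eta_1])\Psi\rangle$. Test \eqref{eq:evol} against the compactly supported function $c_0N(\eta-1)$, and use $\nabla\cdot X=0$. By \eqref{eq:super} and \eqref{eq:prod}, the transport term gives
\[
2\re\langle\Psi,(\hat\eta\Op(\varsigma))_1\Psi\rangle\le2\langle\Psi,\Op(\eta\varsigma)_1\Psi\rangle+C\lambda^2\sigma^2\le C\lambda^2\sigma^2 .
\]
All other terms are paired with families of type B. They are bounded by \eqref{eq:basic} and Proposition \ref{prop:master}.

\emph{The derivative of $\cD$.} Sum \eqref{eq:evol} over the particles. The resulting equation shows that $e^{itH/\hbar}D\Psi_t$ is Lipschitz in $t$ with values in $\cH'$, with a constant that may depend on $N$. Pairing its derivative with $e^{itH/\hbar}\phi\Psi_t$ gives
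\[
\tfrac12\cD'=\re\int\langle\bar X\cdot\nabla\phi\,\Psi,D\Psi\rangle\,d\zeta+\re\int(X\cdot\nabla\chi)\,\langle(\phi\circ\kappa_t)\Psi,w\Psi\rangle\,dz+I_1+I_2 .
\]
Here $I_1$ collects the defect $(\partial_t+X\cdot\nabla)\kappa_t-\bar X\circ\kappa_t$ and, in Case I, the source $\nabla_v\cdot((E-\tilde E)f)$ in the equation for $f$. So $|I_1|\le C\lambda\delta\sqrt\cD$.

The term $I_2$ is $c_0N$ times the pairing of $\tilde\phi\Psi$ with the last three terms of \eqref{eq:evol}. By \eqref{eq:basic} and \eqref{eq:phi}, the two $\cO(\sigma)$ terms contribute at most $C\lambda\sigma\sqrt\cD$. The last term is covered by Proposition \ref{prop:master}, type A.

Since $\chi$ is radial, $|X\cdot\nabla\chi|\le C$ independently of $\beta$. By $w^2\le c_0w$ and \eqref{eq:out}, the second integral is at most $C\sqrt{\cD(m+\sigma^2)}$.

It remains to bound the first integral. In Case I, subtract from $\bar X$ the field $(0,-v\times B(0))$. This field contributes zero, because rotations in $v$ preserve the norm of $\cH'$. In both cases, cut off the remaining field outside a fixed ball containing the support of $D$. In the coordinates $(\lambda q,\zeta')$, we have $\mathcal L=1-\Delta$, and the cut-off field $X_*$ has Lipschitz constant at most $C\lambda$. In Case I this uses \eqref{eq:E} and $\|\nabla B\|_\infty\le M$. For $\varphi=\phi\Psi\in H^2$, integration by parts in these coordinates gives
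\[
\re\int\langle X_*\cdot\nabla\varphi,(1-\Delta)\varphi\rangle=\sum_{a,b}\int\partial_aX_{*,b}\,\re\langle\partial_b\varphi,\partial_a\varphi\rangle-\frac12\int(\nabla\cdot X_*)\big(\|\varphi\|^2+\|\nabla\varphi\|^2\big).
\]
The first integral is therefore at most $C\lambda\cD$.
\end{proof}

\subsection{From the Functional to the Empirical Measure}
For $|\varphi|\le1$ and $\alpha\in\mathbb C$, expanding the squares gives
\begin{equation}\label{eq:var}
\EE\Big|\int\varphi\,d\mu_t-\alpha\Big|^2-\Big\|\Big(\int\varphi w\,dz-\alpha\Big)\Psi\Big\|^2=\frac1N\big\langle\Psi,\big(\Op(|\varphi|^2)-\Op(\varphi)^*\Op(\varphi)\big)_1\Psi\big\rangle\in\Big[0,\frac1N\Big].
\end{equation}
Also, in dimensions $5$ and $6$,
\begin{equation}\label{eq:count}
\frac1N\int_{|p|\le N^{1/6}}\frac{dp}{1+|p|^2}\le C\hbar .
\end{equation}

\begin{lemma}\label{lem:ends}
$\cF(0)\le C\lambda^2(\cI_N^2+\hbar+\delta^2)$, and $\EE\,d(\kappa_\#\mu_t,\bar f_t)^2\le C(\cF(t)+\sigma^2+\delta^2)$.
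\end{lemma}
\begin{proof}
Use \eqref{eq:var} for frequencies $|p|\le N^{1/6}$, and $\|(w-f_0)\Psi_0\|_2\le C$ for the others. This gives $\|(w-f_0)\Psi_0\|_{H^{-1}}^2\le C(\cI_N^2+\hbar)$. At time zero,
\[
D=(\kappa_0)_\#\big(\chi(w-f_0)\big)+(\kappa_0)_\#f_0-\kappa_\#f_0 .
\]
The map $\varphi\mapsto\chi\cdot(\varphi\circ\kappa_0)$ is bounded from $H^1(\R^n)$ to $H^1(\R^6)$, and $\|\cdot\|_{H^{-1}}\le\|\cdot\|_{\cH'}\le\lambda\|\cdot\|_{H^{-1}}$. With \eqref{eq:kap}, this bounds $\cD(0)$. Since $\hat\eta^2\le\Op(\eta^2)$, we also have $m(0)\le\cI_N^2$.

For the second claim, let $\tilde\mu=(\kappa_t)_\#(\chi\mu_t)-\bar f_t$. This measure has total variation at most $2$ and is supported in a fixed ball. Given a test function for $d$, cut it off outside that ball. Then convolve it with a Schwartz approximate identity at scale $\sqrt\hbar$ whose Fourier transform is supported in $\{|p|\le N^{1/6}\}$. The convolution changes it by at most $C\sqrt\hbar$, and its $H^1$ norm stays bounded. Hence
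\[
d(\kappa_\#\mu_t,\bar f_t)^2\le C\int_{|p|\le N^{1/6}}\Big|\int e^{-ip\cdot\zeta}d\tilde\mu\Big|^2\frac{dp}{1+|p|^2}+C\int(1-\chi)\,d\mu_t+C(\hbar+\delta^2).
\]
Take expectations. Use \eqref{eq:var} with $\varphi=\chi e^{-ip\cdot\kappa_t}$, followed by \eqref{eq:count} and \eqref{eq:out}.
\end{proof}

Proposition \ref{prop:gr}, Gr\"onwall's inequality and Lemma \ref{lem:ends} give, in both cases,
\begin{equation}\label{eq:final}
\EE\,d(\kappa_\#\mu_t,\bar f_t)^2\le C\lambda^4e^{C\lambda}\big(\cI_N^2+\sigma^2+\delta^2\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Statements (i) and (ii) are \eqref{eq:final} with the choices of Case I. Comparing sampling with and without replacement shows that $\hus_t^{(k)}$ and $\EE\,\mu_t^{\otimes k}$ differ by at most $k^2/N$ in total variation. Replacing one factor at a time gives $d(\mu_t^{\otimes k},f_t^{\otimes k})\le k\,d(\mu_t,f_t)$. This proves the last statement.
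\end{proof}

\section{Strong Non-Uniform Fields}\label{sec:5}

\begin{lemma}[Corrector]\label{lem:corr}
Under the hypotheses of Theorem \ref{thm:2}, and for $\beta\ge C$, there are maps $\kappa_t:\Omega\to\R^5$ that are $C$-Lipschitz in $(t,z)$ and satisfy \eqref{eq:kap} with $\delta=1/\beta$.
\end{lemma}
\begin{proof}
Write $X=X'+\beta|b|\mathcal T$, where $X'=(v,F)$ and $\mathcal T=(0,\mathbf n\times v)$. The flow $\mathsf R_\alpha$ of $\mathcal T$ rotates $v$ about $\mathbf n(q)$ by the angle $\alpha$, and $\kappa\circ\mathsf R_\alpha=\kappa$. Put
\[
h=X'\cdot\nabla\kappa=\big(v,\ v\cdot(v\cdot\nabla)\mathbf n+\mathbf n\cdot F,\ v\cdot F\big).
\]
The rotational average of $v$ is $v_\parallel\mathbf n$. That of $v\otimes v$ is $v_\parallel^2\,\mathbf n\otimes\mathbf n+(\mathcal E-\frac12v_\parallel^2)(1-\mathbf n\otimes\mathbf n)$. Since $|\mathbf n|=1$, the average of $h$ is $\bar X\circ\kappa$.

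Define
\[
Z_t(z)=-\frac1{2\pi|b(q)|}\int_0^{2\pi}\alpha\,\big(D\mathsf R_\alpha(z)\big)^{-1}X'(\mathsf R_\alpha z)\,d\alpha ,
\]
multiplied by a smooth cutoff equal to one on $\Omega$. This field is bounded and Lipschitz in $(t,z)$, uniformly in $\beta$. On $\Omega$, the chain rule gives
\[
\kappa^{(1)}:=Z_t\cdot\nabla\kappa=-\frac1{2\pi|b|}\int_0^{2\pi}\alpha\,h\circ\mathsf R_\alpha\,d\alpha .
\]
Integration by parts in $\alpha$ yields $|b|\,\mathcal T\cdot\nabla\kappa^{(1)}=\bar X\circ\kappa-h$.

Set $\kappa_t=\kappa\circ(\mathrm{id}+\beta^{-1}Z_t)$. Since $\kappa\in W^{3,\infty}_{\rm loc}$, Taylor's formula gives $\kappa_t=\kappa+\beta^{-1}\kappa^{(1)}+\beta^{-2}\kappa^{(2)}$, with $\kappa^{(1)},\kappa^{(2)}$ uniformly bounded and Lipschitz in $(t,z)$. Therefore
\[
(\partial_t+X\cdot\nabla)\kappa_t=h+|b|\,\mathcal T\cdot\nabla\kappa^{(1)}+O(\beta^{-1})=\bar X\circ\kappa_t+O(\beta^{-1}).
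\]

In cylindrical coordinates, $dz=d\alpha\,d\zeta$, so $\kappa_\#dz\le2\pi\,d\zeta$. For large $\beta$, the maps $\mathrm{id}+s\beta^{-1}Z_t$, $0\le s\le1$, are uniformly bi-Lipschitz. Taking $s=1$ gives the first bound in \eqref{eq:kap}. Integrating in $s$ gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The first claim is \eqref{eq:final} in Case II. For the second, let $E^f$ be the force generated by $f$. Then
\[
\partial_tf+X\cdot\nabla f=\nabla_v\cdot\big((E^f-E)f\big),
\]
and $\chi=1$ on the support of $f$. Define $\cD$ with the scalar function $f_t$ in place of $w$. The proof of Lemma \ref{lem:aux}(a) gives $\|E^f-E\|_{L^2(B_{R_2})}\le C(\sqrt\cD+\delta)$. The right side of the displayed equation is now the only remainder, so the computation of $\cD'$ in Proposition \ref{prop:gr} gives $\cD'\le C(\cD+\delta^2)$. Since $\cD(0)\le C\delta^2$, we obtain $d(\kappa_\#f_t,\bar f_t)\le C/\beta$. The triangle inequality finishes the proof.
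\end{proof}

\appendix
\section{Slater Determinants as Initial Data and Lower Bounds}\label{app:A}

\begin{proof}[Proof of Proposition \ref{prop:opt}]
(a) We use random Slater determinants, in the spirit of Lieb \cite{Li}. The operator $\gamma=\Op(f_0/c_0)$ satisfies $0\le\gamma\le1$ and $\tr\gamma=N$. Choose an orthonormal eigenbasis with eigenvalues $\gamma_j$, and select each index $j$ independently with probability $\gamma_j$. The number of selected indices has mean $N$ and variance at most $N$. Add or remove as few indices as possible to obtain a set $I$ of size $N$, and let $\Psi_I$ be the corresponding Slater determinant.

For $\|O\|\le1$,
\[
\|(\dG(O)-\tr O\gamma)\Psi_I\|^2=\Big|\sum_{j\in I}O_{jj}-\tr O\gamma\Big|^2+\sum_{j\in I,\ j'\notin I}|O_{j'j}|^2 .
\]
The mean of this quantity over $I$ is at most $4N+N$. Let $\mathcal K$ be the symmetric Markov operator with kernel $c_0N|\langle\psi_z,\psi_{z'}\rangle|^2$. Then $\tr(\Op(\varphi)\gamma)=N\int\varphi\,\mathcal Kf_0$. By \eqref{eq:var}, the mean over $I$ of $\EE|\int\varphi\,d(\mu_0-\mathcal Kf_0)|^2$ is at most $6/N$ whenever $|\varphi|\le1$.

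By \eqref{eq:ov}, the kernel of $\mathcal K$ is dominated by a convolution kernel with second moment at most $C\sigma^2$. Hence $\int_{|z|>R}\mathcal Kf_0\le C\sigma^2$ and $\|\mathcal K\varphi-\varphi\|_2\le C\sigma\|\nabla\varphi\|_2$. By duality, $\|\mathcal Kf_0-f_0\|_{H^{-1}}\le C\sigma$. With \eqref{eq:count}, the mean of $\cI_N^2$ over $I$ is at most $C(\sigma^2+\hbar+N^{-1/2})\le C\sigma^2$. Some $I$ satisfies this bound.

(b) This is the standard covering argument. Choose $r=cN^{-1/6}\le1$ so that $N$ balls of radius $r$ have $f$-mass at most $1/2$. Testing against $\min(r,\operatorname{dist}(\cdot,\operatorname{supp}\mu))$ gives $d(\mu,f)\ge r/2$.

(c) The kernel of $\Op(e^{ip\cdot v})$ is supported where $x-x'=-\hbar p$ and $|x-x'|\le2\ell$. Thus, for every state,
\begin{equation}\label{eq:band}
\int e^{ip\cdot v}\,\hus^{(1)}(z)\,dz=0\qquad\text{if }|p|>2/\sigma .
\end{equation}
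Fix a smooth compactly supported probability density $f_*\le c_0/2$ that is even in $v_3$. Put $f_0=f_*\,(1+\sin(3v_3/\sigma))$. The classical flow conserves $v_3$. Testing against $\frac\sigma3\sin(3v_3/\sigma)$ and using \eqref{eq:band} gives
\[
d(\hus_t^{(1)},f_t)\ge\frac\sigma3\int f_*\sin^2(3v_3/\sigma)\,dz\ge c\sigma .
\]
The other inequality follows from $\hus_t^{(1)}=\EE\mu_t$ and convexity.

(d) By \eqref{eq:band}, the velocity marginal of the limit would have a compactly supported Fourier transform. For a compactly supported probability measure, this transform is analytic and nonzero, which is a contradiction.
\end{proof}

\section{Proof of the Corollary and Existence of Classical Solutions}\label{app:B}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\tilde\psi_z$ be the states of \cite{CS}, and let $\tilde{\mathcal U}$ be the associated isometry. The two quantizations of $\varphi$ differ by $\mathcal U^*[\varphi,\mathcal U\tilde{\mathcal U}^*]\,\tilde{\mathcal U}$. If $h$ is Schwartz, rescaling and integration by parts give
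\[
|\langle\psi_z,\tilde\psi_{z'}\rangle|\le C_h\big(1+|z-z'|/\sqrt\hbar\big)^{-8},
\]
because $A$ is Lipschitz and $G$ is bounded. Apply Schur's test in one particle variable at a time. This gives $d(\hus^{(k)},\tilde\hus^{(k)})\le C_hk\sqrt\hbar$ for every state, and hence the stated rate. The map $h\mapsto\tilde{\mathcal U}$ is an isometry from $L^2$ to the operator norm. By density, $d(\hus^{(k)},\tilde\hus^{(k)})\to0$ uniformly in the state for every normalized $h\in L^2$.

Suppose now that $\tilde\hus_0^{(2)}\to f_0^{\otimes2}$ narrowly. Then the same holds for $\hus_0^{(2)}$. So the last term of \eqref{eq:I} tends to zero, and so does the expectation of the integrand for each $p$. By \eqref{eq:var}, \eqref{eq:count} and Plancherel's theorem, the frequencies $|p|\ge L$ contribute at most $C(L^{-2}+\hbar)$. Hence $\cI_N\to0$.

Theorem \ref{thm:1} now gives narrow convergence of $\tilde\hus_t^{(k)}$ to $f_t^{\otimes k}$. For fixed $k$, these densities are uniformly bounded by the Pauli principle. The convergence therefore holds weakly in $L^1$.
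\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
For mollified $W$, solutions are given by the fixed-point argument along characteristics \cite{Do}. We bound them uniformly. Both vector fields are divergence free, so the supremum norm is conserved. Splitting the convolution into a near and a far part gives
\[
\|E\|_\infty\le C\big(1+|\nu_0|(\R^3)\,\|\rho\|_\infty^{2/3}\big).
\]

For \eqref{eq:V}, let $L(t)$ be one plus the largest value of $|z|$ on the support up to time $t$. The magnetic force does no work and $\rho\le CL^3$. Hence $L'\le CL^2$, and $L'\le CL$ if $\nu_0=0$.

For \eqref{eq:GC}, the identity $\nabla\cdot b=0$ shows that $(\mathcal E-\frac12v_\parallel^2)/|b|$ is constant along characteristics. Define $L$ with $|q|+|v_\parallel|$ in place of $|z|$. Then $\rho\le CL$ and $L'\le CL$.

The forces are uniformly log-Lipschitz in $q$, and equicontinuous in $t$ by the continuity equation. Along a subsequence they converge locally uniformly, and so do the flows. This proves (a) and (b).

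For (c), we have $\nabla E=\nabla^2W*\rho$ and $\partial_tE=-\nabla^2W*j$, where $j$ is the current. Both are bounded if $\nu_0=0$. In general, the flow of a log-Lipschitz field and its inverse are H\"older continuous. For \eqref{eq:V} with $\|\nabla B\|_\infty\le M$, this is uniform in $\beta$, because the rotation generated by $B(0)$ preserves distances. If $f_0$ is H\"older continuous, then so is $f_t$, and so is $\bar f_t$ on the invariant set $\{\mathcal E\ge v_\parallel^2/2\}$. Thus $\rho$ and $j$ are H\"older continuous with compact support. The Schauder estimate for $\WC$ bounds $\nabla E$ and $\partial_tE$.
\end{proof}

\end{document}
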